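# Special Lagrangian Fibrations: Rigidity and Splitting.

Claude

*Autonomous unpublished manuscript*

## §0. Introduction.

The Strominger–Yau–Zaslow conjecture [30] proposes to build the mirror of a Calabi–Yau $n$-fold $X$ by dualising a special Lagrangian torus fibration $f:X\to B$. Gross [14] developed this into a program. Each step after the existence of $f$ needs information which the definition of $f$ does not supply, and one is led to three questions.

1. Is $B$ a manifold, and what is its topology?
2. How regular is $f$, and how large is its discriminant?
3. Which fibrations does a given $X$ carry?

In [14] it is assumed that $f$ is a smooth map of manifolds. Joyce [20] then constructed local fibrations in dimension three which are only piecewise smooth and have discriminant of codimension one. The singularities of special Lagrangian currents are still too poorly understood to approach these questions one fibre at a time. We show that much can be proved without describing the singular fibres, and that for hyperkähler manifolds all three questions have complete answers.

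By a *special Lagrangian fibration* we mean a continuous map onto a Hausdorff space whose fibres are connected and form a continuous family of special Lagrangian cycles. We call it an *SYZ fibration* if the smooth torus fibres are dense and the Kähler form is exact near each fibre. Nothing else is assumed about $B$, the regularity of $f$, or the dimension of the discriminant. The manifold $X$ need not be near a large complex structure limit.

**Theorem 0.1.** *Let $X$ be a compact irreducible hyperkähler manifold and $f:X\to B$ an SYZ fibration. Then $B$ has the structure of a normal projective variety, and $f$ is a holomorphic Lagrangian fibration for one of the complex structures of the hyperkähler metric.*

Thus hyperkähler rotation produces every SYZ fibration of such a manifold. All fibres are analytic, the discriminant has real codimension at least two, and Joyce's phenomenon does not occur.

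**Theorem 0.2.** *Let $f:X\to B$ be a special Lagrangian fibration of a compact Calabi–Yau $n$-fold. Then $B$ is an oriented rational homology $n$-manifold, and the ring homomorphism*
$$H^*(B,\mathbf C)\xrightarrow{f^*}H^*(X,\mathbf C)\longrightarrow H^*(X,\mathcal O_X)$$
*is injective. If $f$ is an SYZ fibration, it is an isomorphism.*

**Theorem 0.3.** *Let $X=A\times\prod Y_i\times\prod Z_j$, where $A$ is a flat torus, the $Y_i$ are simply connected with holonomy $SU(n_i)$, $n_i\ge3$, and the $Z_j$ are irreducible hyperkähler. Then every SYZ fibration of $X$ is the product of a linear fibration of $A$, SYZ fibrations of the $Y_i$ over rational homology spheres, and rotated holomorphic Lagrangian fibrations of the $Z_j$.*

Every simply connected Calabi–Yau manifold has this form [5]. So for these manifolds the classification of SYZ fibrations is reduced to the case of holonomy $SU(n)$.

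Let us compare this with earlier work. By results of Li [24] and Blum–Liu [6], fibrations exist on most of $X$ near a polarised maximal degeneration. Engel–Mauri [10] used this to prove that a nonzero nef isotropic line bundle on a hyperkähler manifold defines a holomorphic Lagrangian fibration; the same theorem appears in [28]. Theorem 0.1 is a converse, and the two together give a classification (Corollary 4.1).

For K3 surfaces Theorem 0.1 is classical, because every special Lagrangian surface is holomorphic after rotation. This fails for special Lagrangian submanifolds in higher dimensions [16]. It does hold for those whose class is a power of an isotropic class [10], and we use that observation. In [10] the class is known because it is a vanishing cycle. Our problem is to determine the class of a fibre when no degeneration is given.

Theorem 0.2 is the analogue, for actual fibrations, of a prediction of Kontsevich and Soibelman [23] about collapsed limits. Results of this kind were known for dual complexes of degenerations [22], [27] and for holomorphic fibrations [18].

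In §1 we give the definitions and show that they cover the usual formulations. In §2 we split the constant sheaf off $Rf_*\mathbf Q$ in two ways and deduce Poincaré duality for $B$. The main step is in §3, where we prove a quadratic identity for integration along the fibres. The identity is reduced to the equality of two maps into a constant sheaf, and this can be checked on the torus fibres alone. When there are no singular fibres, the calculation is essentially that of Goldman and Hirsch [13] for parallel forms on affine manifolds. We prove Theorem 0.1 in §4 and Theorem 0.3 in §5. In §6 we show that SYZ duality preserves holonomy, and we extend the main part of Gross's mirror construction for K3 surfaces to higher dimensions.

We do not construct fibrations with holonomy $SU(n)$ or describe their singular fibres. Nor do we know whether every special Lagrangian fibration is an SYZ fibration.

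*Convention.* Cohomology is sheaf cohomology, with rational, real or complex coefficients as the context requires. We denote a closed form and its class by the same letter.

## §1. Special Lagrangian Fibrations.

Throughout, $X$ is a compact connected $n$-fold with a Ricci-flat Kähler form $\omega$ and a holomorphic volume form $\Omega$, normalised so that $\operatorname{Re}\Omega$ is a calibration [15]. A *special Lagrangian cycle* is a nonzero integral $n$-current $T$ with $\partial T=0$ whose mass is $T(\operatorname{Re}\Omega)$. We use the following standard facts [1], [2], [11].

(a) The support of $T$ has finite $n$-dimensional Hausdorff measure, and hence covering dimension at most $n$. It is smooth outside a closed set of Hausdorff dimension at most $n-2$.

(b) The special Lagrangian cycles of a given mass form a compact metrisable space in the weak topology. Convergence implies Hausdorff convergence of supports. It also implies smooth one-sheeted convergence near each smooth point of multiplicity one of the limit.

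The second half of (a) is Almgren's theorem. It is needed only for Proposition 1.3.

**Definition 1.1.** A *special Lagrangian fibration* is a continuous surjection $f:X\to B$ onto a Hausdorff space, with connected fibres $X_b$, together with a weakly continuous family of special Lagrangian cycles $T_b$ with support $X_b$. A fibre is *regular* if $T_b$ is a smooth embedded submanifold of multiplicity one which is homotopy equivalent to $T^n$. We call $f$ an *SYZ fibration* if

(T) the regular fibres lie over a dense subset of $B$;

(E) each fibre has a neighbourhood on which $\omega$ is exact.

The space $B$ is compact, metrisable, connected and locally connected, and $f$ is open by (b). The $T_b$ all have the same rational homology class. We write $T(a)$ for their common value on $a\in H^n(X)$, and $F\in H^n(X,\mathbf Q)$ for the Poincaré dual class. Note that $T(\Omega)>0$ and $F\omega=0$.

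**Lemma 1.2.** *If $T_b$ has a smooth point of multiplicity one, then $B$ is a topological $n$-manifold near $b$. If $X_b$ is regular, then every special Lagrangian cycle close enough to $T_b$ is a regular fibre.*

Proof. Let $D$ be a small normal disc at such a point. By (b), for $b'$ in a neighbourhood $U$ of $b$, the fibre $X_{b'}$ meets $D$ in exactly one point, which depends continuously on $b'$. So $f:D\cap f^{-1}(U)\to U$ is a homeomorphism.

If $X_b$ is regular, then by (b) the nearby special Lagrangian cycles are smooth graphs over $X_b$. By McLean's theorem [26] they form a manifold of dimension $b_1(X_b)=n$. The map $b'\mapsto T_{b'}$ is a continuous injection into this manifold, so it is open by invariance of domain. $\bullet$

The next two propositions explain the scope of Definition 1.1. The first shows that continuity of the cycles is automatic in the settings of Gross and Joyce.

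**Proposition 1.3.** *Let $f:X\to B$ be a continuous surjection onto a Hausdorff space, each of whose fibres is connected and is the support of a special Lagrangian cycle. Then $f$ is a special Lagrangian fibration in either of the following cases.*

1. *The map $f$ is integral ([14], Definition 1.5): the fibres, with multiplicity one, are indecomposable and homologous.*
2. *$B$ is a topological $n$-manifold, and over a dense open set $B_0$ the map $f$ is a bundle of smoothly embedded tori.*

Proof. (1) Each component of the smooth part of $X_b$ is a cycle, because its boundary is a flat $(n-1)$-chain supported on an $\mathcal H^{n-1}$-null set. So the smooth part is connected. By the constancy theorem, any limit of cycles $T_{b_i}$ with $b_i\to b$ is a multiple of $T_b$. It equals $T_b$ since the masses agree.

(2) Poincaré duality gives a Gysin morphism $Rf_*\mathbf Q[n]\to or_B$ to the orientation sheaf, which is nonzero on $H^{2n}(X)$. By (a) it factors through a map $t:R^nf_*\mathbf Q\to or_B$. Over $B_0$ this is integration on the fibre. The nonzero section $t(\operatorname{Re}\Omega)$ orients $B$, and the fibres over $B_0$ are then special Lagrangian cycles of equal mass.

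For $b\in B$, let $T_b$ be a limit of such fibres over points tending to $b$. It is supported in $X_b$ and induces the functional $t_b$ on $H^n(X_b)$. This determines $T_b$. Indeed, its multiplicity at a smooth point of $X_b$ is its value on the class of that point, and the remaining points form an $\mathcal H^n$-null set. Thus $T_b$ is well defined and continuous in $b$.

The union $Y$ of the supports of the $T_b$ is closed, and the Gysin morphism factors through restriction to $Y$. As it is nonzero on $H^{2n}(X)$, we have $Y=X$. So the support of $T_b$ is all of $X_b$. $\bullet$

Condition (E) says that the singular fibres are Lagrangian in the cohomological sense. It is used whenever one regards $\omega$ as a class in $H^1(B,R^1f_*\mathbf R)$.

**Proposition 1.4.** *Condition (E) holds if $f$ is $\mathbf R$-simple in the sense of [14]. It also holds at any fibre which is a Lipschitz neighbourhood retract or has a finite triangulation by Lipschitz simplices. In particular it holds at subanalytic fibres.*

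Proof. In the simple case, a section of $R^2f_*\mathbf R$ which vanishes on the smooth fibres is zero. In the other two cases it suffices to show that $u^*\omega=0$ almost everywhere for each Lipschitz map $u$ from a 2-simplex into $X_b$.

At a point where $du$ exists and has rank two, its image $W$ lies in the support of a tangent cone $C$ of $T_b$. Choose a basis $v_1,v_2$ of $W$. Take a tangent cone of $C$ at $v_1$, and then a tangent cone of the result at $v_2$. This gives a nonzero special Lagrangian cone invariant under translation by $W$. Its tangent planes contain $W$, so $\omega|_W=0$.

Finally, compact subanalytic sets have $C^1$ triangulations [9]. $\bullet$

## §2. The Base.

In this section $f$ is any special Lagrangian fibration. The stalk of $R^qf_*\mathbf Q$ at $b$ is $H^q(X_b,\mathbf Q)$. So $f_*\mathbf Q=\mathbf Q_B$, and $R^qf_*\mathbf Q=0$ for $q>n$.

For $a\in H^n(f^{-1}(U),\mathbf Q)$, the function $b\mapsto T_b(a)$ is continuous with rational values, and hence locally constant. This defines a map of sheaves $t:R^nf_*\mathbf Q\to\mathbf Q_B$. Composing with truncation gives a morphism in the derived category
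$$\tau:Rf_*\mathbf Q[n]\longrightarrow R^nf_*\mathbf Q\xrightarrow{\ t\ }\mathbf Q_B.$$
We write $f_!:H^{p+n}(X)\to H^p(B)$ for the induced map.

**Theorem 2.1.** *The dualising complex of $B$ over $\mathbf Q$ is isomorphic to $\mathbf Q_B[n]$. Thus $B$ is an oriented rational homology $n$-manifold and satisfies Poincaré duality. One can normalise $\int_B:H^n(B)\to\mathbf Q$ so that*
$$\int_X f^*u\cdot a=\pm\int_B u\cdot f_!a,\tag{2.1}$$
*where the sign depends only on the degrees. In particular $f^*H^n(B)$ is spanned by $F$.*

Proof. Choose $s\in H^n(X,\mathbf Q)$ with $T(s)=1$. The composite
$$\mathbf Q_B\longrightarrow Rf_*\mathbf Q\xrightarrow{\ s\ }Rf_*\mathbf Q[n]\xrightarrow{\ \tau\ }\mathbf Q_B$$
is the identity. So $\mathbf Q_B$ is a direct summand of both $Rf_*\mathbf Q$ and $Rf_*\mathbf Q[n]$.

For $U\subseteq B$ open, it follows that $H^p_c(U,\mathbf Q)$ injects into $H^{p+n}_c(f^{-1}(U),\mathbf Q)$, which vanishes for $p>n$. Hence $B$ has cohomological dimension at most $n$ over $\mathbf Q$ ([8], II.16). Verdier duality [19] therefore applies. Let $D_B$ be the dualising complex.

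Since $f$ is proper and $X$ is oriented, the dual of $Rf_*\mathbf Q$ is $Rf_*\mathbf Q[2n]$. So $D_B$ is a direct summand of both $Rf_*\mathbf Q[2n]$ and $Rf_*\mathbf Q[n]$. The cohomology sheaves of the first lie in degrees $[-2n,-n]$. Those of the second lie in degrees $[-n,0]$, with $\mathbf Q_B$ in degree $-n$. Thus $D_B[-n]$ is a sheaf and is a direct summand of $\mathbf Q_B$. It is nonzero because $\operatorname{Hom}(\mathbf Q_B,D_B)=H^0(B)^*$. As $B$ is connected, $D_B\cong\mathbf Q_B[n]$.

Duality now gives an isomorphism
$$\operatorname{Hom}(Rf_*\mathbf Q[n],\mathbf Q_B)\cong H^{2n}(X)^*,$$
which takes $\tau$ to $\int_B\circ f_!$. Since $\tau\neq0$, we can normalise so that $\int_B\circ f_!=\int_X$. Being induced by a morphism of complexes of sheaves, $f_!$ is $H^*(B)$-linear up to sign. This gives (2.1). For $u\in H^n(B)$ with $\int_Bu=1$, it says that $f^*u=\pm F$. $\bullet$

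**Proposition 2.2.** *The homomorphism $H^*(B,\mathbf C)\to H^{0,*}(X)=H^*(X,\mathcal O_X)$ is injective.*

Proof. Its kernel is a graded ideal. By Poincaré duality, a nonzero graded ideal contains $H^n(B,\mathbf C)$. But $F^{0,n}\neq0$, since $T(\Omega)\neq0$. $\bullet$

This proves the first part of Theorem 0.2.

**Corollary 2.3.** *If $X$ has holonomy $SU(n)$, then $B$ is a rational homology sphere. Suppose in addition that $X$ is simply connected, $n\le4$, and each fibre has a smooth point of multiplicity one. Then $B$ is homeomorphic to $S^n$.*

Proof. Here $H^q(X,\mathcal O_X)=0$ for $0<q<n$, which gives the first statement. In the second, $B$ is a manifold by Lemma 1.2. It is simply connected, because a connected covering of $B$ pulls back to a connected covering of $X$. Now apply the classification of surfaces, Perelman's theorem or Freedman's theorem. $\bullet$

## §3. The Leray Spectral Sequence and the Class of a Fibre.

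From now on $f$ is an SYZ fibration. For $0\le k\le n$ define
$$\Phi:H^k(X)\to H^{n-k}(B),\qquad \Phi(a)=f_!(\omega^{n-k}a).$$

**Theorem 3.1.** *For each $k$ there is a constant $C_k\ne0$ such that*
$$\int_B\Phi(a)\,\Phi(c)=C_k\,T(ac)$$
*for all $a\in H^k(X)$ and $c\in H^{n-k}(X)$.*

Proof. It suffices to use real coefficients. Put $p=n-k$ and $\mathcal V=R^1f_*\mathbf R$. We use the Leray spectral sequence $E_2^{i,j}=H^i(B,R^jf_*\mathbf R)$, which is multiplicative ([8], IV.6).

No differential arrives in the columns $i=0,1$ or in the top row $j=n$. So $E_\infty^{i,j}\subseteq E_2^{i,j}$ in these positions. The map $f_!$ is the composite of $t$ with the edge map $H^{p+n}(X)\to E_2^{p,n}$.

By (E), the image of $\omega$ in $E_2^{0,2}$ is zero. So $\omega$ defines an element
$$w\in E_\infty^{1,1}\subseteq H^1(B,\mathcal V).$$
Let $a_0\in H^0(B,R^kf_*\mathbf R)$ be the section defined by $a$. By multiplicativity, the image of $\omega^pa$ in $E_2^{p,n}$ is $w^pa_0$.

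Define a map of sheaves
$$\varphi_a:\mathcal V^{\otimes p}\to\mathbf R_B,\qquad \eta_1\otimes\cdots\otimes\eta_p\mapsto t(\eta_1\cdots\eta_p\,a_0),$$
and let $w^{\otimes p}\in H^p(B,\mathcal V^{\otimes p})$ be the cup power of $w$. Then $\Phi(a)=\pm(\varphi_a)_*w^{\otimes p}$. Here and below the signs depend only on $n$ and $k$. Consequently
$$\Phi(a)\Phi(c)=\pm(\varphi_a\otimes\varphi_c)_*\,w^{\otimes n}.\tag{3.1}$$

Since $w$ has degree one, a permutation of the factors of $\mathcal V^{\otimes n}$ acts on $w^{\otimes n}$ by its sign. So in (3.1) we may replace $\varphi_a\otimes\varphi_c$ by its antisymmetrisation $\operatorname{Alt}(\varphi_a\otimes\varphi_c)$.

*Claim.* There is a constant $\kappa\neq0$, depending only on $n$ and $k$, such that
$$\operatorname{Alt}(\varphi_a\otimes\varphi_c)=\kappa\,T(ac)\,\varphi_1$$
as maps $\mathcal V^{\otimes n}\to\mathbf R_B$.

Both sides take a local section of $\mathcal V^{\otimes n}$ to a locally constant function. Two such functions agree if they agree on a dense set. By (T), it is enough to compare stalks at a point $b$ with regular fibre.

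At such a point, $H^*(X_b)=\bigwedge^*V$ with $V=\mathcal V_b$ of dimension $n$, and $t$ is a volume form on $V$. Up to sign, $\varphi_a$ and $\varphi_c$ are the contractions of $t$ with $a|_{X_b}\in\bigwedge^kV$ and $c|_{X_b}\in\bigwedge^pV$. Their wedge product is a multiple of $\varphi_1=t$. The coefficient is an $SL(V)$-invariant pairing of $\bigwedge^kV$ with $\bigwedge^pV$, and it is nonzero on complementary monomials. It is therefore a universal nonzero multiple of $t(ac)=T(ac)$. This proves the claim.

We obtain $\Phi(a)\Phi(c)=\pm\kappa\,T(ac)\,\Phi(1)$. Finally $\int_B\Phi(1)=\int_X\omega^n\neq0$. $\bullet$

Let $N\subseteq H^*(X,\mathbf C)$ be the ideal of classes $a$ with $Fa=0$.

**Corollary 3.2.**

1. *For $a\in H^k(X)$ with $k\le n$, we have $\omega^k\cdot f^*\Phi(a)=\pm C_k\,Fa$.*
2. *$H^*(X,\mathbf C)=H^{*,0}(X)\oplus N$.*
3. *The map $H^*(B,\mathbf C)\to H^*(X,\mathcal O_X)$ is an isomorphism.*

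Proof. For $c\in H^{n-k}(X)$, formula (2.1) and Theorem 3.1 give
$$\int_X\omega^k\cdot f^*\Phi(a)\cdot c=\pm\int_B\Phi(a)\Phi(c)=\pm C_k\int_XFac.$$
This proves (1), and shows that $\ker\Phi\subseteq N$.

Since $K_X$ is trivial, Serre duality and conjugation show that the product $H^{k,0}\times H^{n-k,0}\to\mathbf C\Omega$ is a perfect pairing. As $T(\Omega)\ne0$, it follows that $H^{k,0}\cap N=0$. Using Proposition 2.2 for the last inequality, we get
$$h^{k,0}\le\dim H^k(X)/N^k\le\dim\Phi(H^k(X))\le b_{n-k}(B)\le h^{0,n-k}=h^{k,0}.$$
So equality holds throughout. Since $N$ contains all classes of degree greater than $n$, this proves (2) and (3). $\bullet$

This completes the proof of Theorem 0.2.

## §4. Hyperkähler Manifolds.

Let $X$ be irreducible hyperkähler with $n=2m$. Let $I,J,K$ be the complex structures, with $\omega=\omega_I$. Up to a phase, $\Omega=(\omega_J+i\omega_K)^m/m!$. Let $q$ be the Beauville–Bogomolov form, so that $\int_X\alpha^{2m}=c_Xq(\alpha)^m$ with $c_X>0$.

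*Proof of Theorem 0.1.*

*Step 1: the class of a fibre.* The ring $H^*(X,\mathcal O_X)$ is a truncated polynomial ring on one generator of degree two. By Theorem 0.2,
$$H^*(B,\mathbf Q)=\mathbf Q[h]/(h^{m+1}),\qquad\deg h=2.$$
Put $\ell=f^*h$. Then $\ell^{m+1}=0$, so $q(\ell)=0$. By Theorem 2.1, $F$ is a nonzero multiple of $\ell^m$. Comparing coefficients of $s^m$ in $\int_X(s\ell+\alpha)^{2m}=c_Xq(s\ell+\alpha)^m$ gives
$$T(\alpha^m)=c\,q(\ell,\alpha)^m,\qquad \alpha\in H^2(X,\mathbf C),\tag{4.1}$$
with $c\ne0$.

*Step 2: the fibres are analytic.* This is the calibration argument of [10], §2. Taking $\alpha=\omega_I$ in (4.1) gives $q(\ell,\omega_I)=0$. Also $q(\ell,\omega_J+i\omega_K)\neq0$, since $T(\Omega)\ne0$. Rotate $J$ and $K$ so that
$$q(\ell,\omega_K)=0,\qquad q(\ell,\omega_J)>0.$$
Then (4.1) shows that $|T(\omega_J^m/m!)|=|T(\Omega)|$, which is the mass of each $T_b$. After changing the signs of $\Omega$ and all the $T_b$ if necessary, each $T_b$ is calibrated by $\omega_J^m/m!$. By King's theorem [21], it is an effective analytic cycle on $(X,J)$.

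Conversely, an effective analytic cycle homologous to $T_b$ has the same mass as $T_b$, and so is special Lagrangian.

*Step 3: the map is holomorphic.* Let $\mathcal C$ be the Barlet space of effective cycles on $(X,J)$ in the class of $T_b$. It is a compact complex space whose topology is the weak topology of currents [4], [12]. The cycles $T_b$ form a closed subset $\mathcal Z\subseteq\mathcal C$ homeomorphic to $B$.

Let $L$ be a regular fibre. By Step 2 and Lemma 1.2, $\mathcal Z$ and $\mathcal C$ agree near $L$. The fibres near $L$ fill an open subset of $X$. So there is an irreducible component $S$ of $\mathcal C$ through $L$ whose cycles cover $X$.

The cycles of $S$ near $L$ are smooth of multiplicity one. Hence there is a dense Zariski open set $S^0\subseteq S$ over which they form a smooth family of submanifolds diffeomorphic to $L$. The set $S^0\cap\mathcal Z$ is nonempty and closed in $S^0$, and it is open by Lemma 1.2. Since $S^0$ is connected, $S^0\subseteq\mathcal Z$, and so $S\subseteq\mathcal Z$. As the cycles of $S$ cover $X$, we have $S=\mathcal Z$.

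The reduced incidence space in $S\times X$ therefore maps homeomorphically onto the manifold $X$. This map is an isomorphism because $X$ is normal. So $f:(X,J)\to S\cong B$ is holomorphic. It lifts to the normalisation of $S$, which maps bijectively to $S$ because the fibres of $f$ are connected. We give $B$ this normal structure.

The fibres are $J$-complex and $\omega_I$ vanishes on them, so they are Lagrangian for $\omega_K+i\omega_I$. Finally, $B$ is Kähler by [31], and hence projective, as is any Kähler base of a Lagrangian fibration of $X$ (see [3]). $\bullet$

Now let $\ell\neq0$ be any rational class with $q(\ell)=q(\ell,\omega)=0$. Its orthogonal projection to the span of $\omega_J,\omega_K$ is nonzero. This projection is a positive multiple of the Kähler class of a unique complex structure $J_\ell$ of the metric, and $\ell$ has type $(1,1)$ for $J_\ell$. Whether $\ell$ is nef on $(X,J_\ell)$ depends only on the line $\mathbf Q\ell$.

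We use the following theorem ([10], Theorem 1.2; also [28]). If $L$ is a nontrivial nef line bundle with $q(L)=0$ on a compact irreducible hyperkähler manifold, then some power of $L$ is the pull-back of an ample line bundle under a Lagrangian fibration.

**Corollary 4.1.** *The SYZ fibrations of $(X,I,\omega)$, with arbitrary phase and regarded as partitions of $X$, correspond bijectively to the lines $\mathbf Q\ell\subseteq H^2(X,\mathbf Q)$ such that $q(\ell)=q(\ell,\omega)=0$ and $\ell$ is nef on $(X,J_\ell)$.*

Proof. By Theorem 0.1, an SYZ fibration gives such a line, namely $f^*H^2(B,\mathbf Q)$. Conversely, the quoted theorem gives a Lagrangian fibration of $(X,J_\ell)$. It is equidimensional [25] over a normal base, so its fibres form a continuous family of cycles [4]. These are special Lagrangian for a suitable phase, and (E) holds by Proposition 1.4. Two fibrations with the same line contract each other's fibres, and so coincide. $\bullet$

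*Example 4.2.* The existence of an SYZ fibration is not a closed condition, even when the Kähler class is fixed.

Let $(X,J)$ be the Hilbert square of a K3 surface with Picard group $\mathbf ZH$, $H^2=2$. Its Picard group is $\mathbf ZH\oplus\mathbf Z\delta$ with $q(\delta)=-2$, and the isotropic lines are spanned by $H\pm\delta$. Neither line contains a nonzero nef class. Indeed, $H+\delta$ is negative on the curves contracted by the Hilbert–Chow morphism. The class $H-\delta$ is negative on the lines in the plane formed by the fibres of the double cover of $\mathbf P^2$.

Choose a Ricci-flat Kähler metric on $(X,J)$. Choose $I$ very general among its complex structures orthogonal to $J$, so that the only integral classes orthogonal to $\omega_I$ lie in $\operatorname{Pic}(X,J)$. By Corollary 4.1, $(X,I,\omega_I)$ has no SYZ fibration in any class or phase.

Now use the local Torelli theorem to perturb the metric. Keep the class $\omega_I$ fixed, and arrange that $q(\omega_K',H-\delta)=0$ but $q(\omega'_K,H)\ne0$. Then $\operatorname{Pic}(X,J')=\mathbf Z(H-\delta)$. The Kähler cone is the whole positive cone [7], [17], so $H-\delta$ is nef and an SYZ fibration exists.

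## §5. Products.

Let $X=X_1\times X_2$ be a product of Calabi–Yau manifolds of dimensions $n_1,n_2$, with $b_1(X_1)=0$. By uniqueness of Ricci-flat metrics, $\omega=\omega_1+\omega_2$. Write $\Omega=\Omega_1\wedge\Omega_2$ with each $\Omega_i$ normalised.

**Theorem 5.1.** *After adjusting the phases of $\Omega_1$ and $\Omega_2$, every SYZ fibration of $X$ is a product $f_1\times f_2$ of SYZ fibrations of $X_1$ and $X_2$.*

Proof. *Step 1: the class $F$ is a product.* By Corollary 3.2(2), projection along $N$ is a ring homomorphism $r:H^*(X,\mathbf C)\to H^{*,0}(X)$. We have $r(\omega)=0$. Since $b_1(X_1)=0$, we may write
$$r(\omega_1)=-r(\omega_2)=\alpha_1+\alpha_2,\qquad\alpha_i\in H^{2,0}(X_i).$$
Applying $r$ to $\omega_1\Omega_1=0$ gives $\alpha_2\Omega_1=0$, so $\alpha_2=0$. Likewise $\alpha_1=0$. Hence
$$F\omega_1=F\omega_2=0.$$
By the hard Lefschetz theorem on each factor, $F\in H^{n_1}(X_1)\otimes H^{n_2}(X_2)$.

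It follows that $F\Omega_2=u\,\omega_2^{n_2}$ for some $u\in H^{n_1}(X_1)$ with $\omega_1u=0$. Thus $F\Omega_2=\omega^{n_2}u$. Multiplication by $\omega^{n_2}$ is injective on $H^{n_1}(X)$, so Corollary 3.2(1) shows that $f^*\Phi(\Omega_2)\in H^{n_1}(X_1)$. In the same way $f^*\Phi(\Omega_1)\in H^{n_2}(X_2)$.

By Theorems 2.1 and 3.1, the product of these two classes is a nonzero multiple of $F$. So $F$ is a tensor of rank one, and the homology class of $T_b$ is $z_1\times z_2$ with $z_i\in H_{n_i}(X_i,\mathbf Q)$.

*Step 2: each regular fibre is a product.* Multiply $\Omega_1$ and $\Omega_2$ by opposite phases so that $\int_{z_1}\Omega_1$ is real. Then $\int_{z_2}\Omega_2$ is real too, and
$$T(\Omega_1\wedge\overline\Omega_2)=T(\Omega).$$
So each $T_b$ is also special Lagrangian when the complex structure of $X_2$ is reversed. The Kähler form is then $\omega_1-\omega_2$. Hence both $\omega_1$ and $\omega_2$ vanish on a regular fibre $L$.

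The projections of a tangent space of $L$ to the two factors are isotropic. They have dimensions at most $n_1$ and $n_2$, so the tangent space is their sum. By the constant rank theorem, $L$ is locally a product.

Let $L_1\subseteq X_1$ and $L_2\subseteq X_2$ be the connected components of the two slices of $L$ through a point. Then $L$ and $L_1\times L_2$ are compact connected real analytic submanifolds sharing an open subset, so they are equal. Each $L_i$ is a homotopy torus and has constant phase. Its class is a multiple of $z_i$, so it is special Lagrangian for $\Omega_i$ when suitably oriented.

*Step 3: the factors vary independently.* Let $v$ be the mass of $T_b$. For a regular fibre put $v_i(b)=\operatorname{Vol}(L_i)$, so that $v_1(b)v_2(b)=v$. These volumes take finitely many values, because the $[L_i]$ are integral classes with fixed product. Let $v_i^*$ be their maxima. Define real currents on $X_1$ and $X_2$ by
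$$S^1_b(\gamma)=\frac{v_1^*}{v}\,T_b(\gamma\wedge\operatorname{Re}\Omega_2),\qquad S^2_b(\gamma)=\frac{v_2^*}{v}\,T_b(\operatorname{Re}\Omega_1\wedge\gamma).$$
They are continuous in $b$, and for a regular fibre $S^i_b=(v_i^*/v_i(b))[L_i]$. By (T) and compactness, every $S^i_b$ has the form $\lambda C$, where $C$ is a special Lagrangian cycle and $\lambda\ge1$ lies in a fixed finite set. Also, for every $b$,
$$T_b=\frac{v}{v_1^*v_2^*}\,S^1_b\times S^2_b.\tag{5.1}$$

*Claim.* If $L_1\times L_2$ is a regular fibre with $\operatorname{Vol}(L_1)=v_1^*$, and $x_1\in L_1$, then $S^1_{f(x_1,y)}=[L_1]$ for all $y\in X_2$.

The set of such $y$ is closed and nonempty. Let $y'$ be close to a point of this set. Then $S^1_{f(x_1,y')}=\lambda C$ is close to $[L_1]$. A limit of integral cycles of bounded mass is integral, so $\lambda=1$. By Lemma 1.2, $C\times L_2$ is a fibre of $f$. By (5.1) the support of $C$ contains $x_1$, so this fibre meets $L_1\times L_2$. Hence $C=[L_1]$. The set is therefore open, which proves the claim.

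Apply the claim, and its counterpart for a factor $L_2'$ of volume $v_2^*$, at a point of $L_1\times L_2'$. By (5.1), the fibre through that point is $(v/v_1^*v_2^*)[L_1\times L_2']$. Integrality gives $v_1^*v_2^*\le v$. So $v_i(b)=v_i^*$ for every regular fibre, and $T_b=S^1_b\times S^2_b$ is always a product of special Lagrangian cycles.

The claim now applies to all regular fibres. Their union is dense in $X$, since $f$ is open. By continuity, $S^i_{f(x_1,x_2)}$ depends only on $x_i$. Call it $f_i(x_i)$, and let $B_i$ be the image of $f_i$ in the space of cycles. The fibres of $f_i$ are the supports of these cycles, and $f=f_1\times f_2$ under the resulting homeomorphism $B\cong B_1\times B_2$. Conditions (T) and (E) pass to the factors. $\bullet$

*Proof of Theorem 0.3.* Apply Theorem 5.1 repeatedly, and then Corollary 2.3 and Theorem 0.1. It remains to treat the flat torus $A$.

By Theorem 0.2, the cohomology of its base is generated in degree one. So the class of a fibre is a simple $n$-vector $\xi$, where $n=\dim A$. It is Lagrangian because $F\omega=0$. Hence $|\xi|=|\Omega(\xi)|$, which is the mass of $T_b$. But $\xi$ is the integral of the unit tangent $n$-vector of $T_b$, so this tangent vector is constant. The regular fibres are thus parallel affine subtori, and by continuity so are all fibres. $\bullet$

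## §6. The Mirror.

Dual fibrations have the same base, whatever is done with their singular fibres. This alone has the following consequence.

**Corollary 6.1.** *If $X$ and $\check X$ have SYZ fibrations over the same base, then $H^*(X,\mathcal O_X)\cong H^*(\check X,\mathcal O_{\check X})$ as graded rings. If both are simply connected, they have the same holonomy group. In particular, a simply connected SYZ mirror of an irreducible hyperkähler manifold is irreducible hyperkähler, and both fibrations are holomorphic after rotation.*

Proof. The first statement is Theorem 0.2. For $X=\prod Y_i\times\prod Z_j$, the ring has one generator of degree $n_i\ge3$ for each $Y_i$, and one generator of degree two for each $Z_j$. The degrees of a minimal set of generators determine the $n_i$. The subring generated in degree two has Poincaré polynomial $\prod_j(1+t^2+\cdots+t^{\dim Z_j})$, which determines the dimensions of the $Z_j$. The last statement follows from Theorem 0.1. $\bullet$

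Theorem 0.1 also lets us extend the construction of [14], §7. Put $\Omega_n=\Omega/\operatorname{Vol}(X_b)$, and let $B_0$ be the locus over which $f$ is a submersion. Items (1)–(3) of Conjecture 6.6 of [14] ask for a Calabi–Yau manifold $\check X$, fibred over $B$, whose fibres over $B_0$ are dual to those of $f$ and satisfy
$$[\iota(v)\check\omega]=[\iota(v)\operatorname{Im}\Omega_n],\qquad[\iota(v)\operatorname{Im}\check\Omega_n]=[\iota(v)\omega]\tag{6.1}$$
for $v\in T_bB_0$. Here duality identifies $H^1(\check X_b)$ with $H^{n-1}(X_b)$, and $H^{n-1}(\check X_b)$ with $H^1(X_b)$.

Let $X$, $f$, $J$ and $\ell$ be as in the proof of Theorem 0.1, so that $\Omega=(\omega_J+i\omega_K)^m/m!$. The classes in $\ell^\perp\subseteq H^2(X,\mathbf R)$ restrict to zero on smooth fibres, by (4.1) and the Hodge index theorem. So each $\mathbf B\in\ell^\perp/\mathbf R\ell$ defines a class in $H^1(B_0,R^1f_*\mathbf R)$, which plays the role of the $B$-field.

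We say that $f$ is *principally polarised* if $[\omega_J|_{X_b}]=a\theta$ with $a>0$ and $\theta$ a principal polarisation. This always holds for manifolds of $K3^{[m]}$ type [32].

**Theorem 6.2.** *Suppose that $f$ is principally polarised, and is general in the sense that $\operatorname{Pic}(X,J)\cap\ell^\perp\subseteq\mathbf Q\ell$. For each $\mathbf B\in\ell^\perp/\mathbf R\ell$ outside a countable union of affine subspaces of codimension two, there is a hyperkähler manifold $\check X_{\mathbf B}$ with a dual SYZ fibration satisfying (6.1) and*
$$\operatorname{Vol}(\check X_b)=1/\operatorname{Vol}(X_b).$$
*These manifolds have the same underlying fibred manifold. For two values $\mathbf B,\mathbf B'$, the difference of the classes $\operatorname{Re}\check\Omega_n$ defines the element $\mathbf B-\mathbf B'$ of $H^1(B_0,R^{n-1}\check f_*\mathbf R)\cong H^1(B_0,R^1f_*\mathbf R)$.*

Proof. Put $\sigma=\omega_K+i\omega_I$. Let $\eta$ be a Fubini–Study form on $B$, and scale $\ell$ so that $\ell=[f^*\eta]$. By [29], for each $t\in\mathbf C$ the form $\sigma+tf^*\eta$ is holomorphic symplectic for a complex structure $J_t$ of Kähler type. The map $f$ remains a holomorphic Lagrangian fibration, with the same complex structure on its fibres.

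Lift $\mathbf B$ to $\ell^\perp$ and set
$$\check\omega_K+i\check\omega_I=\frac ia(\sigma+tf^*\eta),\qquad\kappa=a^{-2}\omega_J-a^{-1}\mathbf B+s\ell.$$
Since $q(\kappa,\ell)>0$, there are unique $t\in\mathbf C$ and $s\in\mathbf R$ such that $q(\kappa,\sigma+t\ell)=0$ and $q(\kappa)=q(\check\omega_I)$. Explicitly,
$$t=-a\,q(\mathbf B,\sigma)/q(\omega_J,\ell),$$
which is a surjective real linear function of $\mathbf B$.

For $t$ outside a countable set, $\operatorname{Pic}(X,J_t)=\operatorname{Pic}(X,J)\cap\ell^\perp$. The Kähler cone is then the positive cone [7], [17], so $\kappa$ is a Kähler class. Let $\check\omega_J$ be its Ricci-flat representative. Then $(\check\omega_I,\check\omega_J,\check\omega_K)$ is a hyperkähler structure. Put
$$\check\omega=\check\omega_I,\qquad \check\Omega=(\check\omega_J+i\check\omega_K)^m/m!,\qquad\check f=f.$$
Since $\kappa|_{X_b}=a^{-1}\theta$, the fibres of $f$ and $\check f$ have volumes $a^m$ and $a^{-m}$.

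Let $\Theta=\theta^{m-1}/(m-1)!$. The pairing $(x,y)\mapsto\int_{X_b}xy\Theta$ between $H^1(X_b,\mathbf Z)$ and $H^1(\check X_b,\mathbf Z)$ is unimodular and monodromy invariant, so it makes the fibres dual. It identifies $y$ with $y\Theta\in H^{n-1}(X_b)$, and $x$ with $-x\Theta\in H^{n-1}(\check X_b)$. Since $\omega_K$ and $\check\omega_K$ vanish on the fibres,
$$[\iota(v)\operatorname{Im}\Omega_n]=a^{-1}[\iota(v)\omega_K]\Theta=[\iota(v)\check\omega]\Theta,$$
$$[\iota(v)\operatorname{Im}\check\Omega_n]=a\,[\iota(v)\check\omega_K]\Theta=-[\iota(v)\omega]\Theta.$$
These are the identities (6.1).

Over $B_0$, the classes $\mathbf B$ and $\check\omega_K$ lie in the first step of the Leray filtration, and $\ell$ lies in the second. Modulo the second step, the part of $\operatorname{Re}\check\Omega_n$ which depends on $\mathbf B$ is therefore $-\mathbf B\Theta$. This corresponds to $\mathbf B$ under the identification above. $\bullet$

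*Remark 6.3.* Theorem 6.2 gives items (1)–(3) of Gross's conjecture and the volume relation of [14], Remark 6.8. It gives the dependence on $\mathbf B$ required in item (4) over $B_0$, up to a choice of origin. We have not treated torsion $B$-fields, the exceptional values of $\mathbf B$, or items (5) and (6).
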